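\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{thmtools}
\usepackage{cleveref}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Obf}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\Ppoly}{\mathsf{P/poly}}
\newcommand{\NPpoly}{\mathsf{NP/poly}}
\newcommand{\eps}{\varepsilon}

\title{Random sieving is optimal for Valiant--Vazirani isolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a satisfiable Boolean circuit with $n$ inputs. A procedure isolates $C$ if it outputs a circuit that accepts one solution of $C$ and nothing else. We show that the best success probability an efficient procedure can guarantee is
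$$
\frac{1+o(1)}{n \ln 2},
$$
assuming that subexponentially secure indistinguishability obfuscation exists and that $\coNP \not\subseteq \NPpoly$. This value is achieved by a random sieve that never reads the circuit. Under these assumptions, this answers the question of Dell, Kabanets, van Melkebeek \& Watanabe (2013), including the leading constant.

We also find the optimal probability when many solutions are allowed to survive, and we derive the order $1/n$ from other assumptions.
\end{abstract}

\section{Introduction}

The theorem of Valiant and Vazirani \cite{VV86} is the standard way to reduce an $\NP$ search problem to one with a unique solution. Given a circuit with $n$ inputs, it adds random constraints that discard some of the solutions. If there was a solution to begin with, then with probability $\Omega(1/n)$ exactly one remains. The constraints are chosen without looking at the circuit, and the factor $n$ is the cost of guessing the logarithm of the number of solutions.

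Dell, Kabanets, van Melkebeek \& Watanabe \cite{DKMW13} asked whether this probability can be improved by a procedure that does read the circuit. They proved a bound of $O(1/n)$ for a class of black-box procedures. For general procedures, they showed that success noticeably above $2/3$ implies $\NP \subseteq \Ppoly$. Ben Daniel \cite{BD26a} recently reached the same conclusion from any constant success probability. In \cite{BD26b} he obtained nearly inverse-linear barriers for procedures whose output is an explicit system of linear equations.

We close the remaining gap under two standard assumptions, with no restriction on how the procedure reads its input or on the form of its output. Write $\Sol(C)$ for the set of solutions of a circuit $C$. A \emph{pruning procedure} $P$ is a randomized polynomial-time algorithm, possibly with polynomial advice, that maps each circuit $C$ to a circuit $P(C)$ on the same inputs with $\Sol(P(C)) \subseteq \Sol(C)$. Its success probability is
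$$
p(n) = \inf_C \ \Pr\bigl[\, |\Sol(P(C))| = 1 \,\bigr],
$$
where $C$ ranges over the satisfiable circuits with $n$ inputs.

\begin{theorem}\label{thm:main}
There is a pruning procedure, using no advice, with $p(n) \geq (1-o(1))/(n \ln 2)$. If a subexponentially secure indistinguishability obfuscator exists and $\coNP \not\subseteq \NPpoly$, then every pruning procedure satisfies
\[
\liminf_{n \to \infty} \ n \, p(n) \leq \frac{1}{\ln 2}.
\]
\end{theorem}

(Some assumption is unavoidable, since $\NP \subseteq \Ppoly$ allows $p(n) = 1$. The inclusion $\coNP \subseteq \NPpoly$ would collapse the polynomial hierarchy \cite{Yap83}. Its failure gives hardness only at infinitely many lengths, hence the lower limit.)

The first statement is a routine sharpening of \cite{VV86}. For the second we use the fractional charges with which Faber \& Harris \cite{FH26} found the extremal hypergraph for the Isolation Lemma. We send these charges along growing solution sets, and find one step at which the procedure must react to the arrival of new solutions. Obfuscation lets us make their arrival depend on a given instance of satisfiability, which adds its variables only once, however long the sequence of sets is.

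The cryptographic side draws on earlier ideas. Enlarging an obfuscated set through a hidden trigger comes from Zhandry's subspace-hiding obfuscation \cite{Zha19}. Ilango, Li \& Williams \cite{ILW23} combined subexponential obfuscation with $\NP \neq \coNP$ to prove hardness of range avoidance. Ilango \& Lombardi \cite{IL25} use obfuscation to turn worst-case instances into random ones.

\section{Definitions and first reductions}

We write $[T] = \{1,\dots,T\}$ and $H_T = 1 + \frac12 + \dots + \frac1T$. The \emph{length} of a circuit is the length of its binary description. It is at least the number of inputs, and it can be increased by padding. An \emph{$(m,s)$-circuit}, for $1 \leq m \leq s$, is a circuit with $m$ inputs and length at most $s$.

Our starting point is the identity that bounds the incoming charge in \cite{FH26}, written here in terms of complementary sets. Its weights are those of the Shapley value \cite{Sha53}.

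\begin{proposition}[\cite{FH26}]\label{prop:fh}
For every non-empty $W \subseteq [T]$,
$$
\sum_{j \in W} \ \sum_{A \subseteq [T] \setminus W} \frac{1}{T \binom{T-1}{|A|}} = 1.
$$
\end{proposition}
\begin{proof}
Order $[T]$ uniformly at random. The summand is the probability that $A$ is the set of predecessors of $j$. Exactly one $j \in W$ has no predecessor in $W$.
\end{proof}

This explains the constant in \Cref{thm:main}. Give each non-empty $B \subseteq [T]$ the weight $1/(T\binom{T-1}{|B|-1})$. The sets of size $t$ have total weight $1/t$, so all sets together have weight $H_T$. By \Cref{prop:fh}, the sets meeting a given $W$ exactly once have total weight at most one. Hence no random set $W$ meets every $B$ exactly once with probability above $1/H_T$. For $T = 2^n$, this is less than $1/(n \ln 2)$. The bound is asymptotically attained.

\begin{proposition}\label{prop:sieve}
For $2 \leq M \leq 2^n$, one can sample in time $n^{O(1)}$ a circuit whose solution set $W \subseteq \bits^n$ satisfies
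$$
\Pr\bigl[\, |S \cap W| = 1 \,\bigr] \geq \frac{1-o(1)}{\ln M} \qquad \text{for all $S \subseteq \bits^n$ with $1 \leq |S| \leq M$.}
$$
The term $o(1)$ depends only on $M$ and vanishes as $M \to \infty$.
\end{proposition}
\begin{proof}
Let $k = 2\lceil \log_2 M \rceil$. Choose $U$ uniformly in $[0,1]$ and put $\rho = (kM)^{-U}$, so that $\rho$ has density $1/(\rho \ln (kM))$ on $[1/(kM), 1]$. Independently, let $h: \bits^n \to [0,1]$ have uniform, $k$-wise independent values. Set $W = \{x : h(x) \leq \rho\}$.

Let $N = |S|$ and $X = |S \cap W|$, and put $b_\ell(X) = \sum_{j=1}^{\ell} (-1)^{j-1} j \binom{X}{j}$. Since $k$ is even, the Bonferroni inequalities give
$$
b_k(X) \leq \mathbf{1}[X=1] \leq b_{k+1}(X).
$$
Given $\rho$, the mean of $b_k(X)$ is the same as if $X$ were binomial with parameters $N,\rho$. We apply the first inequality to $X$ and the second to the binomial variable, and get
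$$
\Pr[X = 1 \mid \rho] \geq N \rho (1-\rho)^{N-1} - \frac{(N\rho)^{k+1}}{k!}.
$$
Integrating over $1/(kM) \leq \rho \leq \min\{1, \sqrt{k}/N\}$ yields
$$
\Pr[X=1] \geq \frac{1}{\ln (kM)} \left( 1 - \frac1k - e^{-\sqrt k} - \frac{k^{(k+1)/2}}{(k+1)!} \right) = \frac{1-o(1)}{\ln M}.
$$

To implement this, take the leading $2n+2$ bits of $h$ from a random polynomial of degree less than $k$ over the field of order $2^{2n+2}$. Regard the other bits as independent and never sample them. Compute $\rho$ to within $2^{-2n-2}$. The rounding changes $W$ only if $|h(x) - \rho| \leq 2^{-2n-1}$ for some $x$, which has probability at most $2^{-n} \leq 1/M$.
\end{proof}

For a general procedure, the set $W$ depends on the circuit. We control this dependence with obfuscation \cite{BGI12}.

\begin{definition}\label{def:io}
A \emph{subexponentially secure indistinguishability obfuscator}, or simply an \emph{obfuscator}, is a randomized polynomial-time algorithm that takes $1^\lambda$ and a circuit $F$ of length at most $\lambda$, and outputs a circuit $\Obf_\lambda(F)$ computing the same function as $F$. For some constants $\gamma > 0$ and $\lambda_0$, it must satisfy the following. If $\lambda \geq \lambda_0$, and $F,F'$ have length at most $\lambda$ and compute the same function, then every circuit $D$ of size at most $2^{\lambda^\gamma}$ has
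$$
\bigl| \Pr[D(\Obf_\lambda(F)) = 1] - \Pr[D(\Obf_\lambda(F')) = 1] \bigr| \leq 1/\lambda.
$$
\end{definition}

This follows from the usual notion of security against distinguishers of subexponential size, after padding $F$ to length $\lambda$. By fixing coins, it also covers randomized $D$. See \cite{JLS21} for a construction of obfuscation from well-studied assumptions.

From a procedure that succeeds too often, we will build the following object.

\begin{definition}
A \emph{refuter} of width $\ell$ for $(m,s)$-circuits consists of an integer $\theta$ and a deterministic circuit that maps each $(m,s)$-circuit $C$ to a rectangular array of circuits with $\ell$ inputs. We require that $C$ is unsatisfiable if and only if every row of the array has at least $\theta$ satisfiable entries. The size of the refuter includes its output gates.
\end{definition}

\begin{theorem}\label{thm:refuter}
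Fix an obfuscator, a pruning procedure, and $0 < \eta \leq 1$. There is a constant $c \geq 1$ with the following property. If $1 \leq m \leq s$ and $L, \tau \geq 1$ are integers, $T = 2^\tau$, and
\begin{equation}\label{eq:hyp}
p(m + L\tau) \cdot L \, (H_T - 1) \geq 1 + \eta,
\end{equation}
then $(m,s)$-circuits have a refuter of width $L\tau$ and size at most $(sLT)^c$.
\end{theorem}

\begin{proof}[Proof of \Cref{thm:main}, given \Cref{thm:refuter}]
For the first statement, output the conjunction of $C$ with the circuit from \Cref{prop:sieve}, where $M = 2^n$.

For the second, suppose that $p(n) \geq (1+\eps)/(n \ln 2)$ for some $0 < \eps \leq 1$ and all large $n$. Choose a constant $\tau$ such that
$$
(1+\eps) \, \frac{\tau \ln 2 - 1}{(\tau+1) \ln 2} \geq 1 + \frac{\eps}{2}.
$$
Given $m \leq s$, take $L = s$. Then $s \leq m + L\tau \leq L(\tau+1)$, and $H_T \geq \tau \ln 2$. So (\ref{eq:hyp}) holds with $\eta = \eps/2$ for all large $s$, and there are refuters of size $s^{O(1)}$.

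A nondeterministic circuit can run the refuter, guess an assignment for each entry of the array, and check that at least $\theta$ guesses in every row are solutions. It accepts exactly the unsatisfiable $(m,s)$-circuits. Thus $\coNP \subseteq \NPpoly$.
\end{proof}

The constant comes out exactly because $m$ enters (\ref{eq:hyp}) additively. The next two sections prove \Cref{thm:refuter}.

\section{A charging lemma for boxes}

Most subsets of $\bits^n$ have no small circuit, so we cannot use \Cref{prop:fh} with $T = 2^n$. We use its weights on product sets instead, one coordinate at a time.

Fix $L \geq 1$ and $T \geq 2$. A \emph{box} is a product $A = A_1 \times \dots \times A_L$ of non-empty subsets of $[T]$. A box $B$ \emph{covers} $A$ in coordinate $i$ if it is obtained from $A$ by adding one new element to $A_i$.

For $i \in [L]$ and $t \in [T]$, the \emph{layer} $\Lambda_{i,t}$ consists of the boxes with
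$$
A_1 = \dots = A_{i-1} = [T], \qquad |A_i| = t, \qquad |A_{i+1}| = \dots = |A_L| = 1.
$$
Thus $|\Lambda_{i,t}| = \binom{T}{t} T^{L-i}$, and $\Lambda_{i,T} = \Lambda_{i+1,1}$ for $i < L$. For $2 \leq t \leq T$, a \emph{step of type $(i,t)$} is a pair $(A,B) \in \Lambda_{i,t-1} \times \Lambda_{i,t}$ with $A \subset B$. Along this step, $A$ sends to $B$ the charge
$$
a(A,B) := \frac{1}{T^{L-i}} \cdot \frac{1}{T \binom{T-1}{t-1}}.
$$

\begin{lemma}\label{lem:flow}
Along the steps of type $(i,t)$, each $A \in \Lambda_{i,t-1}$ sends total charge $1/|\Lambda_{i,t-1}|$. Each $B \in \Lambda_{i,t}$ receives total charge $1/|\Lambda_{i,t}|$, in equal parts from the $t$ boxes that it covers in coordinate $i$.
\end{lemma}
\begin{proof}
Each $A$ lies in $T-t+1$ such steps and each $B$ lies in $t$ of them. Now use
\[
T \binom{T-1}{t-1} = (T-t+1) \binom{T}{t-1} = t \binom{T}{t}. \qedhere
\]
\end{proof}

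In the next lemma, $r(A,B)$ should be read as the probability that some solution in $A$ survives when the full solution set is $B$.

\begin{lemma}\label{lem:charge}
Let $r(A,B) \in [0,1]$ be given for all boxes $A \subseteq B$, and let $p \geq 0$. Suppose that for every box $B$ and every $i$ with $|B_i| \geq 2$,
\begin{equation}\label{eq:loss}
\sum_{\substack{A \,:\, B \text{ covers } A \\ \text{in coordinate } i}} \bigl( r(B,B) - r(A,B) \bigr) \geq p.
\end{equation}
Then some step $(A,B)$ satisfies
$$
r(A,A) - r(A,B) \geq \frac{pL(H_T - 1) - 1}{L(T-1)}.
$$
\end{lemma}
\begin{proof}
Let $q_{i,t}$ be the average of $r(B,B)$ over $B \in \Lambda_{i,t}$. For each step, write
$$
r(A,A) - r(A,B) = \bigl( r(A,A) - r(B,B) \bigr) + \bigl( r(B,B) - r(A,B) \bigr).
$$
Multiply by $a(A,B)$ and sum over the steps of type $(i,t)$. By \Cref{lem:flow}, the first bracket contributes $q_{i,t-1} - q_{i,t}$. Every such step has charge $1/(t|\Lambda_{i,t}|)$, so by (\ref{eq:loss}) the second bracket contributes at least $p/t$.

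Now sum over all types. Since $q_{i,T} = q_{i+1,1}$, the first contributions telescope, and
$$
\sum_{\text{steps } (A,B)} a(A,B) \bigl( r(A,A) - r(A,B) \bigr) \geq q_{1,1} - q_{L,T} + L \sum_{t=2}^T \frac{p}{t} \geq pL(H_T-1) - 1.
$$
Each of the $L(T-1)$ types carries total charge one, so the lemma follows by averaging.
\end{proof}

\section{Proof of \Cref{thm:refuter}}\label{sec:proof}

Fix the obfuscator $\Obf$, the procedure $P$, the integers $m,s,L,\tau$, and a number $0 < \delta \leq 1$ to be chosen at the end. Put $T = 2^\tau$ and $n = m + L\tau$, and identify $\bits^n$ with $[T]^L \times \bits^m$. Hypothesis (\ref{eq:hyp}) is not used until the last subsection.

Let $\lambda = \lceil sLT/\delta \rceil^{c_0}$. We take the integer $c_0$, depending only on $\Obf$ and $P$, so large that:
\begin{enumerate}
\item[(a)] $\lambda \geq \max\{\lambda_0, 4/\delta\}$;
\item[(b)] every circuit obfuscated below has length at most $\lambda$;
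\item[(c)] a circuit of size $2^{\lambda^\gamma}$ can run $P$ on an $n$-input circuit produced by $\Obf_\lambda$, and test whether the result has a solution in any one prescribed subset of $\bits^n$.
\end{enumerate}
Such a constant exists. The circuits in (b) will have length $(sLT)^{O(1)}$, independently of $\lambda$. The test in (c) takes size $2^n \lambda^{O(1)}$, and $n \leq sLT$.

For a circuit $F$ with $n$ inputs and length at most $\lambda$, and a set $\Gamma \subseteq \bits^n$, define
$$
\pi(F,\Gamma) = \Pr\bigl[\, \Sol(P(\Obf_\lambda(F))) \cap \Gamma \neq \emptyset \,\bigr].
$$
By (a), (c) and \Cref{def:io},
\begin{equation}\label{eq:io}
|\pi(F,\Gamma) - \pi(F',\Gamma)| \leq \delta/4 \qquad \text{whenever } \Sol(F) = \Sol(F').
\end{equation}

\subsection{Hiding a box in a circuit}

A \emph{mask} is an array $R$ of strings $R_{i,j} \in \bits^m$, for $i \in [L]$ and $j \in [T]$. For $z \in [T]^L$ and a box $A$, let
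$$
R(z) = R_{1,z_1} \oplus \dots \oplus R_{L,z_L}, \qquad \Gamma(A,R) = \{ (z, R(z)) : z \in A \}.
$$
Fix a circuit $F_{A,R}$ of length $(sLT)^{O(1)}$ with solution set $\Gamma(A,R)$. For boxes $A \subseteq B$, define
\begin{equation}\label{eq:r}
r(A,B) = \E_R \, \pi\bigl( F_{B,R}, \, \Gamma(A,R) \bigr),
\end{equation}
where the mask $R$ is uniformly random.

We claim that these numbers satisfy (\ref{eq:loss}) with $p = p(n)$. Fix $B$ and $i$ with $|B_i| \geq 2$, and let
$$
W = \Sol(P(\Obf_\lambda(F_{B,R}))) \subseteq \Gamma(B,R).
$$
Then $r(B,B) - r(A,B)$ is the probability that $W$ is non-empty and misses $\Gamma(A,R)$. The circuit given to $P$ is satisfiable and has $n$ inputs, so with probability at least $p(n)$ the set $W$ is a single point $(z,R(z))$. In that event $W$ misses $\Gamma(A,R)$ for the box $A$ obtained by deleting $z_i$ from $B_i$. This proves the claim.

\subsection{Planting an instance}

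We next show that if enlarging the solution set makes the old solutions less likely to survive, then their survival is evidence of unsatisfiability.

\begin{proposition}\label{prop:plant}
Suppose that $A \subseteq B \subset B'$ are boxes, $B'$ covers $B$, and
$$
r(A,B) - r(A,B') \geq \delta.
$$
Then $(m,s)$-circuits have a refuter of width $L\tau$ and size $\lambda^{O(1)}$, where the exponent depends only on $\Obf$ and $P$.
\end{proposition}

\begin{proof}
We first reduce to instances with at most one solution. Run the Valiant--Vazirani procedure $O(s^2)$ times on an $(m,s)$-circuit. If the circuit is unsatisfiable, so is every output. If it is satisfiable, then some output has exactly one solution, except with probability less than $2^{-s-1}$. There are fewer than $2^{s+1}$ circuits, so we can fix coins that work for all of them. Let $s' = (2s)^{O(1)}$ bound the length of the outputs.

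Say that $B'$ is obtained by adding $j$ to $B_i$. For a mask $R$ and an $(m,s')$-circuit $C$, let $G_{R,C}$ be a circuit, constructed in polynomial time, that accepts $(z,y)$ exactly when
$$
\bigl( z \in B \text{ and } y = R(z) \bigr) \quad \text{or} \quad \bigl( z \in B' \setminus B \text{ and } C(y \oplus R(z)) = 1 \bigr).
$$
Let $\omega$ consist of a uniform mask $R$ and coins for $\Obf$ and $P$. Let $Q_\omega(C)$ be the circuit with input $z \in [T]^L$ that accepts when
$$
z \in A \quad \text{and} \quad (z,R(z)) \in \Sol\bigl(P(\Obf_\lambda(G_{R,C}))\bigr).
$$
It has $L\tau$ inputs. For fixed $\omega$, the map $C \mapsto Q_\omega(C)$ is computed by a circuit of size $\lambda^{O(1)}$. Moreover,
$$
\Pr_\omega[\, Q_\omega(C) \text{ is satisfiable} \,] = \E_R \, \pi\bigl(G_{R,C}, \Gamma(A,R)\bigr).
$$
We estimate this probability in two cases.

\medskip
\noindent\textbf{Case I: $C$ has no solution.} Then $\Sol(G_{R,C}) = \Gamma(B,R) = \Sol(F_{B,R})$. By (\ref{eq:io}) and (\ref{eq:r}), the probability is at least $r(A,B) - \delta/4$.

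\medskip
\noindent\textbf{Case II: $C$ has exactly one solution $w$.} Let $R'$ agree with $R$, except that $R'_{i,j} = R_{i,j} \oplus w$. A point $z \in B'$ lies outside $B$ precisely when $z_i = j$. Hence $R'(z) = R(z)$ on $B$, and $R'(z) = R(z) \oplus w$ on $B' \setminus B$. It follows that
$$
\Sol(G_{R,C}) = \Gamma(B',R') = \Sol(F_{B',R'}), \qquad \Gamma(A,R) = \Gamma(A,R').
$$
The mask $R'$ is again uniform. By (\ref{eq:io}) and (\ref{eq:r}), the probability is at most $r(A,B') + \delta/4$.

\medskip
Neither bound depends on $C$. By Hoeffding's inequality and a union bound, there are $\omega_1, \dots, \omega_N$ with $N = O(s'/\delta^2)$ such that, for every $(m,s')$-circuit $C$, the fraction of satisfiable circuits among
\begin{equation}\label{eq:row}
Q_{\omega_1}(C), \ \dots, \ Q_{\omega_N}(C)
\end{equation}
differs from the above probability by less than $\delta/4$. Put $\theta = \lceil N (r(A,B) + r(A,B'))/2 \rceil$. Then at least $\theta$ of these circuits are satisfiable in Case I, and fewer than $\theta$ in Case II.

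The refuter computes the $O(s^2)$ Valiant--Vazirani outputs, and writes the row (\ref{eq:row}) for each output $C$. On an unsatisfiable input, every row is in Case I. On a satisfiable input, some row is in Case II.
\end{proof}

\subsection{Finishing the proof}

Take $\delta = \eta/(LT)$. The numbers (\ref{eq:r}) satisfy (\ref{eq:loss}) with $p = p(n)$. So \Cref{lem:charge} and (\ref{eq:hyp}) give a step $(A,B)$ with
$$
r(A,A) - r(A,B) \geq \frac{\eta}{L(T-1)} \geq \delta.
$$
Apply \Cref{prop:plant} to the boxes $A \subseteq A \subset B$. The resulting refuter has width $L\tau$ and size $\lambda^{O(1)} \leq (sLT)^c$, where $c$ depends only on $\Obf$, $P$ and $\eta$. This establishes \Cref{thm:refuter}, and with it \Cref{thm:main}.

\section{Extensions}

We may relax the goal and allow up to $K = K(n)$ solutions to survive. Define $p_K(n)$ in the same way as $p(n)$, using the event $1 \leq |\Sol(P(C))| \leq K$.

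\begin{proposition}\label{prop:few}
Assume that an obfuscator exists and that $\coNP \not\subseteq \NPpoly$.
\begin{enumerate}
\item[(i)] If $K \to \infty$ and $K = 2^{o(n)}$, then the maximum of $\liminf n \, p_K(n) / \log_2 K$ over all pruning procedures is $1$.
\item[(ii)] If $K = 2^{\alpha n}$ with $0 < \alpha < 1$ fixed, then the maximum of $\liminf p_K(n)$ over all pruning procedures is $1/\lceil 1/\alpha \rceil$.
\end{enumerate}
\end{proposition}

For example, even cutting down to $2^{0.99n}$ solutions while keeping at least one cannot be guaranteed with probability $0.51$.

\begin{proof}
Let $N$ be the number of solutions. Suppose we keep each assignment with probability $\rho$, pairwise independently. If $g \leq N\rho \leq K/g$, then by the inequalities of Chebyshev and Markov, between $1$ and $K$ solutions survive with probability at least $1 - 2/g$.

(i) Choose an integer $j \in [-\log_2 K, n]$ uniformly and take $\rho = \min\{1, 2^{-j}\}$. If $N \leq K$, then every $j \leq 0$ succeeds. If $N > K$, then $(1-o(1))\log_2 K$ values of $j$ meet the condition above with $g = \log_2 K$. So the value $1$ is attained. Conversely, follow any procedure by the sieve of \Cref{prop:sieve} with $M = \lfloor K \rfloor$. The combination isolates with probability at least $(1-o(1)) p_K(n)/\ln K$, and \Cref{thm:main} gives the upper bound.

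(ii) Let $k = \lceil 1/\alpha \rceil$ and $d = \lfloor \alpha n - 2\log_2 n \rfloor$. First try $n^{2k}$ random assignments, and if one is a solution keep only that one. Otherwise choose $j \in \{0,\dots,k-1\}$ uniformly and take $\rho = 2^{-jd}$. The choice $j=0$ succeeds for $N \leq K$. A choice $j \geq 1$ succeeds with probability $1-o(1)$ for $n2^{jd} \leq N \leq K2^{jd}/n$. These ranges cover all $N \leq 2^n/(2^{k-1}n^{2k-1})$, and for larger $N$ the random trials succeed with probability $1-o(1)$. So the value $1/k$ is attained.

Conversely, suppose that $p_K(n) \geq p := 1/k + \eps$ for some $\eps > 0$ and all large $n$. As $(k-1)\alpha < 1$, there is a positive integer $b$ with $\alpha((k-1)b+1) \leq b-1$. Given $m \leq s$ with $s$ large, use the construction of \Cref{sec:proof} with
$$
T = 2, \qquad \Delta = bs, \qquad L = (k-1)\Delta, \qquad \delta = \eps/L.
$$
Then $n = m+L$ and $K2^{-\Delta} \leq 2^{-s}$. Choose $z \in [2]^L$ uniformly, and let $B^{(u)}$ be the box of points that agree with $z$ in all coordinates after the $u$th. Write
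$$
\bar r(u,v) = \E_z \, r(B^{(u)},B^{(v)}) \qquad \text{for } 0 \leq u \leq v \leq L.
$$
Given $B^{(u+\Delta)}$, each of its points lies in $B^{(u)}$ with probability $2^{-\Delta}$. Hence a surviving set of size at most $K$ meets $\Gamma(B^{(u)},R)$ with probability at most $2^{-s}$, and so
$$
\bar r(u,u+\Delta) \leq \bar r(u+\Delta,u+\Delta) - p + 2^{-s}.
$$
We also have $\bar r(0,0) \geq p$ and $\bar r(L,L) \leq 1$. Summing over $u = 0, \Delta, \dots, (k-2)\Delta$ gives, for large $s$,
$$
\sum_u \bigl( \bar r(u,u) - \bar r(u,u+\Delta) \bigr) \geq kp - 1 - k2^{-s} \geq \eps.
$$
The left side is the sum of the $L$ differences $\bar r(u,v) - \bar r(u,v+1)$ with $u \leq v < u+\Delta$. So for some $u,v,z$, the boxes $B^{(u)} \subseteq B^{(v)} \subset B^{(v+1)}$ satisfy the hypothesis of \Cref{prop:plant}. This gives refuters of size $s^{O(1)}$, and therefore $\coNP \subseteq \NPpoly$.
\end{proof}

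If we give up the leading constant, then hardness against deterministic circuits is enough. Part (i) below gives $\liminf n\,p(n) < \infty$ from obfuscation together with subexponential hardness of $\NP$. Part (ii) uses no obfuscation, but needs exponential hardness for general circuits. It is the case $L=1$ of our charging argument, and is close in spirit to \cite{DKMW13,BD26a}.

\begin{proposition}
Suppose that some pruning procedure has $n \, p(n) \to \infty$, and let $\eps > 0$.
\begin{enumerate}
\item[(i)] If an obfuscator exists, then satisfiability of $(m,s)$-circuits is decided by circuits of size $2^{O(s^\eps)}$.
\item[(ii)] In any case, it is decided by circuits of size $O(2^{\eps m} s^{c_1})$, where $c_1$ does not depend on $\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small constant $0 < \beta \leq 1/2$. We may assume $s \geq 2$.

(i) For $m \geq m_0(\beta)$, condition (\ref{eq:hyp}) holds with $\eta = \tau = 1$ and $L = \lfloor \beta m \rfloor$. So \Cref{thm:refuter} reduces an instance with $m$ inputs and length $s$ to at most $s^{2c}$ instances with $\lfloor \beta m \rfloor$ inputs and length at most $s^{2c}$. Here $c$ does not depend on $\beta$. Repeat until fewer than $m_0$ inputs remain, and then use exhaustive search. This takes at most $k = \lceil \log s / \log (1/\beta) \rceil$ rounds, so the total size is $2^{m_0} s^{O((2c)^k)}$. Since
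$$
(2c)^k \leq 2c \cdot s^{\log(2c)/\log(1/\beta)},
$$
the claim follows for small enough $\beta$.

(ii) By the first paragraph of the proof of \Cref{prop:plant}, it suffices to separate the unsatisfiable $(m,s)$-circuits from the uniquely satisfiable ones. Take $L = 1$, $\tau = \lceil \beta m \rceil$ and $T = 2^\tau$. For large $m$ we have $p(m+\tau)(H_T - 1) \geq 2$, and bounded $m$ is handled by exhaustive search.

Let $\mu_0$ and $\mu_1$ be any distributions on the unsatisfiable and the uniquely satisfiable circuits, respectively. For non-empty $B \subseteq [T]$, draw $C_1, \dots, C_T$ independently, with $C_j \sim \mu_1$ for $j \in B$ and $C_j \sim \mu_0$ otherwise. Apply $P$ to the circuit $(j,y) \mapsto C_j(y)$. Let $r(A,B)$ be the probability that some solution $(j,y)$ with $j \in A$ survives. These numbers satisfy (\ref{eq:loss}) with $p = p(m+\tau)$, since a lone survivor $(j,y)$ is missed by $A = B \setminus \{j\}$. By \Cref{lem:charge}, there are $A$ and $j^* \notin A$ with
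$$
r(A,A) - r(A, A \cup \{j^*\}) \geq 1/T.
$$

Now treat $C_{j^*}$ as the input. By averaging, fix the other circuits, their solutions, and the coins of $P$. Checking whether one of these known solutions survives is then a deterministic test of size $(sT)^{O(1)}$. Its acceptance probability under $\mu_0$ exceeds that under $\mu_1$ by at least $1/T$.

Since $\mu_0,\mu_1$ were arbitrary, the minimax theorem gives a distribution on such tests with gap at least $1/T$ between every unsatisfiable circuit and every uniquely satisfiable one. By Hoeffding's inequality and a union bound, a threshold of $O(sT^2)$ sampled tests separates the two classes. Its size is $(sT)^{O(1)} = 2^{O(\beta m)} s^{O(1)}$, and we take $\beta$ small.
\end{proof}

We do not know whether the upper bound in \Cref{thm:main} follows from $\coNP \not\subseteq \NPpoly$ alone.

\end{document}
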